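# A Tight Round–Bandwidth Tradeoff for Connectivity in the Broadcast Congested Clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many rounds are needed to decide whether an $n$-vertex graph is connected, when every vertex knows its own neighborhood and broadcasts $b$ bits per round. One round suffices when $b=\Theta(\log^3 n)$ [AGM12], and this bandwidth is optimal for one round [Yu21]. We show that each further round is worth a constant factor of bandwidth.

We prove that every randomized protocol needs $\Omega(\log(\log^3 n/b))$ rounds. In particular, $\Omega(\log\log n)$ rounds are needed at the standard bandwidth $b=O(\log n)$. We also give a protocol that finds a spanning forest in $O(1+\log(\log^3 n/b))$ rounds whenever $\log^2 n\le b\le\log^3 n$. The round complexity is therefore determined up to a constant factor throughout this range.

## 1 Introduction

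In the broadcast congested clique $\mathsf{BCAST}(b)$, the vertices of a graph $G$ have labels $1,\dots,n$, and each vertex knows the labels of its neighbors. In every round, each vertex broadcasts $b$ bits to all others. The vertices share random bits. We require the output to be determined by the transcript and the shared bits, which costs at most one extra round.

For connectivity, the one-round case is understood. The sketch of Ahn, Guha and McGregor [AGM12] yields a spanning forest from $O(\log^3 n)$ bits per vertex. Nelson and Yu [NY19] proved this optimal for spanning forests, and Yu [Yu21] proved it optimal for the decision problem.

These lower bounds do not apply to a second round, and interaction appears to be very powerful. The hard instances of [NY19, Yu21] hide the important edges of a vertex among many useless ones. After one round, the vertex knows which of its edges are useless, and it can simply announce an important one. The published bounds leave open whether a constant number of rounds suffices at bandwidth $O(\log n)$, as it does in the unicast model [JN18].

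We show that it does not, and that extra rounds lower the bandwidth at an exponential rate at best.

**Theorem 1.** *There is a constant $C$ such that every randomized $r$-round protocol in $\mathsf{BCAST}(b)$ that decides connectivity with probability at least $2/3$ satisfies*
$$\max\{b,\log n\}\ \ge\ \frac{\log^3 n}{C^{\,r}}.$$
*Consequently $r=\Omega(\log(\log^3 n/b))$, and $r=\Omega(\log\log n)$ when $b\le\log^{3-\varepsilon}n$ for a constant $\varepsilon>0$.*

We also show that the exponential rate is attained.

**Theorem 2.** *For $\log^2 n\le b\le \log^3 n$, a spanning forest can be found with high probability in $O(1+\log(\log^3 n/b))$ rounds of $\mathsf{BCAST}(b)$.*

In this range, deciding connectivity and finding a spanning forest both take $\Theta(1+\log(\log^3 n/b))$ rounds. For example, the complexity is $\Theta(\log\log n)$ at bandwidth $\log^2 n$, and $\Theta(\log\log\log n)$ at bandwidth $\log^3 n/\log\log n$. Theorem 1 also holds below bandwidth $\log^2 n$, but we give no matching algorithm there.

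### 1.1 Related work

**Connectivity in several rounds.** Montealegre and Todinca [MT16] gave a deterministic $O(r)$-round protocol with bandwidth $O(n^{1/r}\log n)$. Jurdziński and Nowicki [JN17] gave a deterministic $O(\log n/\log\log n)$-round protocol with bandwidth $O(\log n)$. We know of no better published bound at bandwidth $\log^2 n$.

Pai and Pemmaraju [PP19] proved lower bounds of $\Omega(\log n/b)$ rounds for deterministic connectivity and for randomized computation of the components. They observed that a reduction from two-party communication cannot give more, so that method says nothing once $b\ge\log n$.

**Round elimination.** Assadi, Kol and Zhang [AKZ22], building on Alon, Nisan, Raz and Weinstein [ANRW15], proved $\Omega(\log\log n)$ lower bounds for maximal independent set and maximal matching at every polylogarithmic bandwidth. From them we take the plan of embedding one small instance among many independent ones and sampling the first round publicly. Their hiding argument cannot work for connectivity, which is solvable in one round at bandwidth $O(\log^3 n)$.

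**One round without shared randomness.** The complexity of this case is very different. See [HKT+19] for private coins, and [RT26, HL26] for deterministic protocols.

### 1.2 Tools

In the problem $\mathsf{UR}^{\subset}_{\mathsf{dec}}$, Alice holds $S\subseteq[U]$. Bob holds $T\subsetneq S$ and a partition $(P_1,P_2)$ of $[U]\setminus T$, one part of which contains $S\setminus T$. After one message from Alice, Bob must name that part. Public randomness is allowed.

**Lemma 3** ([Yu21, Section 3]). *Let $U$ be a large perfect cube and let $\exp(-U^{1/4})<\delta<1/\log^4U$. There is a distribution of instances on which every protocol with error at most $\delta$ sends $\Omega(\log(1/\delta)\log^2U)$ bits. In this distribution, $|S|=U^{1/3}$, $|S\setminus T|\ge U^{1/4}$, and the index of the part containing $S\setminus T$ is a fair coin independent of $(S,T)$.*

The last sentence is read off from the construction in [Yu21].

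Below, *distance* means total variation distance, and the *overlap* of two distributions is one minus their distance. If a fair coin selects one of two distributions, the optimal error in guessing the coin from a sample is half their overlap.

**Fact 4.** *Suppose $X_1,\dots,X_k$ are independent given $Z$, the variable $M$ has $B$ bits, and $i\in[k]$ is uniform and independent of all of these. Resampling $M$ from its distribution given $Z$ changes the distribution of $(i,Z,X_i,M)$ by distance at most $\sqrt{B/k}$. If each $X_j$ is a fair bit given $Z$, then the distributions of $(i,Z,M)$ given $X_i=0$ and given $X_i=1$ are at distance at most $2\sqrt{B/k}$.*

This follows from $\sum_j I(X_j;M\mid Z)\le B$ and Pinsker's inequality.

### 1.3 Organization

Section 2 outlines both proofs. Section 3 constructs a gadget that hides the neighborhood of one vertex for one round. Section 4 uses it to prove Theorem 1. Section 5 proves Theorem 2 and can be read independently.

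## 2 Overview

### 2.1 The obstacle

We would like to embed an $m$-vertex graph in a graph with $\mathrm{poly}(m)$ vertices so that the first round reveals nothing about it. The obvious method is to give every vertex $x$ many decoy neighbors.

Linear sketches defeat this method. Adding the sketches of a set of vertices cancels every edge inside the set. An observer who knows which decoys hang off $x$ can therefore remove them and obtain a clean sketch of the real edges.

### 2.2 Overview of the lower bound

The observer must be made unsure which vertices to add up. Lemma 3 provides this uncertainty, though only rarely. When messages have $o(\log^3 m)$ bits, a decoy fails with probability $1/\mathrm{poly}(m)$ to reveal whether it hangs off $x$ or off a remote part of the graph. We give $x$ so many decoys that polynomially many of them fail. Its message then carries almost no information about any one neighbor.

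Each decoy is attached to a *pool* of vertices, which also see its edges. Following [NY19], we keep the pools small compared with the number of vertices attached to them. This is done at two scales. The pools belonging to $x$ receive many additional decoys, and the remote pools are shared by many independent copies of the whole instance.

The first round is only hidden temporarily. In the second round the decoys identify themselves, and the first message of $x$ becomes informative. We pay for this by adding its length to that of the next message. Eliminating a round thus takes a constant root of the number of vertices and increases the length of the first message additively. This gives the bound $\log^3 n/C^r$.

### 2.3 Overview of the algorithm

One factor $\log n$ in the AGM sketch pays for guessing the size of a cut. If every vertex is responsible for edges to at most $D$ components, large cuts can be found by direct sampling, and this factor drops to $\log D$.

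We reduce $D$ to about $\sqrt D$ in three rounds. We sample components at rate $1/D$, and let their neighbors reveal all incoming connections. These stars allow us to rank the components so that each one sees only about $D$ clusters of its own rank within *two* steps. A graph whose two-step neighborhoods have size about $D$ can then be contracted and reoriented to have degree about $\sqrt D$.

## 3 Hiding One Neighborhood

Let $m$ be sufficiently large, and set
$$U=m^{45},\qquad \delta=U^{-1/100},\qquad n\ge m^{1000}.$$
Fix a deterministic first round on $n$ vertices whose messages have $B\le c\log^3m$ bits. The constant $c>0$ is chosen so that $B$ is below the bound of Lemma 3.

We build graphs on abstract vertices and give these vertices independent uniform labels from $[n]$. A message is a function of the sender's label and the set of its neighbors' labels. We extend this function arbitrarily to multisets, so that it is defined when labels collide. Collisions are accounted for in Section 4.

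There are $m$ *inner* vertices. An inner vertex $x$ receives a *gadget*, consisting of an *anchor* adjacent to $x$ and $U$ independent *units*.

**Distribution of one unit.** A unit has a *private pool* $Q$ and a *remote pool* $R$, each with $U$ vertices. Every vertex of $Q$ is adjacent to the anchor.

The unit also has $U^2$ *children*. Each child independently draws a pair $(t,s)$ distributed as $(|T|,|S\setminus T|)$ in Lemma 3, and receives $t$ leaves of its own. One uniformly random child is *special*, and the others are *ordinary*.

- An ordinary child has one more leaf, called its *port*. It chooses $Q$ or $R$ by a fair coin, and is adjacent to a uniform $s$-subset of the chosen pool.
- The special child depends on a fair bit $a$. If $a=1$, it is adjacent to $x$ and to a uniform $s$-subset of $Q$. If $a=0$, it is adjacent to a uniform $(s+1)$-subset of $R$.

Within the gadget, every vertex is connected either to $x$ or to a remote pool, and no path joins $x$ to a remote pool.

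We divide the data of a gadget into three parts.

- The *layout* $\lambda$ consists of all labels, including those of the inner vertices, all pairs $(t,s)$, and the choice of special children.
- The *hidden state* $h_x$ consists of the coins, the bits $a$ and the subsets.
- The *transcript* $\tau_x$ consists of the messages of $x$, the children and the private pools. It excludes the messages of the remote pools.

The vertex $x$ may also be adjacent to a set $N$ of other inner vertices. The main result of this section is that the layout and transcript barely depend on $N$.

**Lemma 5.** *For every $N$, the distribution of $(\lambda,\tau_x)$ is at distance $O(mU^{-1/11})$ from its distribution when $N=\emptyset$.*

The proof rests on a statement about a single unit. The *view* of a unit is its part of the layout, together with the messages of its children and its private pool. Let $\kappa$ be the pair of labels of $x$ and its anchor, and let $\ell$ be the label of the special child. Given $(\kappa,\ell)$, let $\omega(\kappa,\ell)$ be the overlap between the distributions of the view for $a=0$ and for $a=1$.

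**Lemma 6.** $\Pr_{\kappa,\ell}[\omega(\kappa,\ell)<\delta]\le U^{-1/11}$.

We prove Lemma 6 in Section 3.1, after deriving Lemma 5 from it.

*Proof of Lemma 5.* It suffices to show that adding one inner vertex $u$ to $N$ changes the distribution by $O(U^{-1/11})$.

Let $\Gamma_\kappa=\{\ell:\omega(\kappa,\ell)\ge\delta\}$. By Lemma 6 and Markov's inequality, except with probability $3U^{-1/11}$, we have $|\Gamma_\kappa|\ge n/2$ and the label of $u$ lies in $\Gamma_\kappa$. Condition on such a $\kappa$, and on the event that the label of $u$ lies in $\Gamma_\kappa$.

For $\ell\in\Gamma_\kappa$, the distribution of a unit's view given $a$ can be written as $\delta\nu+(1-\delta)\nu_a$, where $\nu$ depends only on $(\kappa,\ell)$. We generate each unit as follows. Draw $\ell$ and $a$. If $\ell\in\Gamma_\kappa$, declare the unit *free* with probability $\delta$. Draw the view of a free unit from $\nu$, and the view of any other unit from its appropriate conditional distribution.

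Each unit is free independently with probability at least $\delta/2$. The number $f$ of free units is therefore at least $\delta U/4$, except with probability $e^{-\Omega(\delta U)}$.

Condition on the set of free units, on the labels $\ell$ and bits $a$ of the other units, and on the labels of $N$. Let a fair bit $a_u$ decide whether $u$ is adjacent to $x$. The $f$ special children of the free units and the vertex $u$ now form $f+1$ independent, identically distributed pairs. Each pair consists of a uniform label in $\Gamma_\kappa$ and a fair bit.

The message of $x$ is a symmetric function of these pairs, because it depends only on the multiset of labels whose bit is $1$. We may thus regard $u$ as a uniformly random one of the pairs. By Fact 4, the joint distribution of the $f+1$ labels and the message of $x$ changes by at most
$$2\sqrt{B/(f+1)}\le U^{-1/3}$$
between $a_u=0$ and $a_u=1$.

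Given these labels and the conditioning, the rest of $(\lambda,\tau_x)$ is generated without using any of the $f+1$ bits. It cannot increase the distance. ∎

### 3.1 Overlap in one unit

*Proof of Lemma 6.* Introduce a third state $*$ for the special child, in which it is adjacent to $x$ and to a uniform $s$-subset of $R$. This state is used only in the analysis. We show that states $1$ and $*$ overlap, and that states $*$ and $0$ are close.

**The special child does not reveal its pool.** Let $\sigma$ be uniform in $\{1,*\}$, and put the special child in state $\sigma$. We claim that, for every fixed $(\kappa,\ell)$, any guess of $\sigma$ from the layout and the children's messages errs with probability greater than $\delta$.

Suppose otherwise. We solve an instance $(S,T,P_1,P_2)$ from Lemma 3 as follows. The players publicly choose independent uniform labels $g(1),\dots,g(U)$. Alice sends the message of a vertex with label $\ell$ whose neighbors have the labels $g(S)$ and the label of $x$.

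Bob uses $g(T)$ as the labels of the special child's leaves. He pads $g(P_1)$ with fresh labels to a list of length $U$, permutes it uniformly, and uses it as the labeling of $Q$. He obtains the labeling of $R$ from $g(P_2)$ in the same way. He generates the ordinary children himself.

All these labels are independent and uniform, and $S\setminus T$ occupies a uniform $s$-subset of the positions in its pool. Bob therefore has a correctly distributed sample, in which $\sigma=1$ exactly when $S\setminus T\subseteq P_1$. He answers with error at most $\delta$ from a $B$-bit message, contradicting Lemma 3.

**The private pool adds little.** Keep the same experiment, but let $(\kappa,\ell)$ be random. The special child is now distributed exactly as an ordinary child, with $x$ playing the role of its port. Equivalently, we may generate $U^2$ ordinary children, choose a uniform index $j^*$, and take the port label of child $j^*$ as the label of $x$.

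Let $Z$ consist of the layout of these ordinary children, the pools and the anchor, together with the children's messages. Given $Z$, the children's choices of pool are independent. The messages of $Q$ have $UB$ bits in total. They do not depend on $j^*$, since no vertex of $Q$ is adjacent to a port.

By Fact 4, resampling the messages of $Q$ given $Z$ changes their joint distribution with $(j^*,Z,\sigma)$ by at most $\sqrt{B/U}\le U^{-1/3}$. Let $e_1(\kappa,\ell)$ be this distance conditioned on $(\kappa,\ell)$, so that $\mathbb E\,e_1\le U^{-1/3}$.

The resampled messages are of no help in guessing $\sigma$. Hence any guess from the full view errs with probability at least $\delta-e_1(\kappa,\ell)$. The overlap between states $1$ and $*$ is at least $2\delta-2e_1(\kappa,\ell)$.

**States $*$ and $0$ are close.** In both states the special child has no neighbor in $Q$. We only need to compare the layout together with that child's message $M$.

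Fix $(t,s)$, and fix the labels of the child and its leaves. Draw a list of $U+1$ independent labels and a uniform position $i$. The label at position $i$ belongs to $x$, and the others, in order, belong to $R$. Let $A$ be a uniform $(s+1)$-subset of the positions, and make the child adjacent to $A$. Conditioning on $i\in A$ gives state $*$, and conditioning on $i\notin A$ gives state $0$.

Fix the list. Put $p=(s+1)/(U+1)\le1/2$, and let $X_j$ indicate the event $j\in A$. Writing $H_2$ for binary entropy,
$$\sum_j I(X_j;M)\le (U+1)H_2(p)-\log\binom{U+1}{s+1}+B\le \log(U+2)+B.$$
Let $d_j$ be the distance between the distributions of $M$ given $X_j=1$ and given $X_j=0$. Pinsker's inequality gives
$$I(X_j;M)\ge 2p(1-p)^2d_j^2\ge p\,d_j^2/2.$$
Since $s\ge U^{1/4}$, we obtain
$$\mathbb E_i\, d_i\le\sqrt{\frac{2(B+\log(U+2))}{s+1}}\le U^{-1/9}.$$
Thus, if $e_2(\kappa,\ell)$ is the distance between the views in states $*$ and $0$ given $(\kappa,\ell)$, then $\mathbb E\,e_2\le U^{-1/9}$.

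Combining the steps, $\omega\ge2\delta-2e_1-e_2$. By Markov's inequality,
$$\Pr[\omega<\delta]\le 3U^{-1/9}/\delta\le U^{-1/11}.\qquad∎$$

## 4 Round Lower Bound

**Theorem 1 (restated).** *There is a constant $C$ such that every randomized $r$-round protocol in $\mathsf{BCAST}(b)$ that decides connectivity with probability at least $2/3$ satisfies $\max\{b,\log n\}\ge\log^3 n/C^r$.*

For the induction, we allow the first message to be longer than the others. An *$(r,B,b)$-protocol* has $r$ rounds, with messages of $B$ bits in the first round and $b$ bits in the later rounds.

**Lemma 7.** *Let $m$ be sufficiently large, and let $n\ge m^{1000}$. For every distribution $\mathcal D$ on $m$-vertex graphs, there is a distribution $\mathcal D^+$ on $n$-vertex graphs with the following property. Suppose $r\ge1$, $B\le c\log^3m$, and an $(r,B,b)$-protocol decides connectivity on $\mathcal D^+$ with error $\varepsilon$. Then an $(r-1,\ B+b+\lceil4\log m\rceil,\ b)$-protocol decides connectivity on $\mathcal D$ with error at most $\varepsilon+1/m$.*

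*Proof of Theorem 1.* Let $m=\lfloor n^{1000^{-r}}\rfloor$. If $m$ is below a fixed constant, then $\log n=O(1000^r)$ and the theorem holds for a large enough $C$. So assume that $m$ is large.

Put $m_j=m^{1000^j}$ for $0\le j<r$, and $m_r=n$. Let $\mathcal D_0$ be a path or an empty graph on $m$ vertices, each with probability $1/2$. Let $\mathcal D_{j+1}=\mathcal D_j^+$, on $m_{j+1}$ vertices.

Start with an $r$-round protocol on $\mathcal D_r$ with error at most $1/3$, and apply Lemma 7 repeatedly. Since $4\sum_{j<r}\log m_j\le\log n$, the first message never exceeds $r(b+1)+\log n$ bits.

If this quantity is at most $c\log^3m$, all $r$ applications are valid. They produce a protocol with no communication whose error on $\mathcal D_0$ is at most
$$\frac13+\sum_{j<r}\frac1{m_j}<\frac12,$$
which is impossible. Hence
$$r(b+1)+\log n>c\log^3m=\Omega\!\left(\log^3n/10^{9r}\right),$$
and the inequality in the theorem follows.

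For $b\ge\log n$, this gives $r=\Omega(\log(\log^3n/b))$ directly. For $b<\log n$, it gives $r=\Omega(\log\log n)$, which is at least a constant multiple of $\log(\log^3n/b)$. ∎

### 4.1 Eliminating one round

We now prove Lemma 7, with $U=m^{45}$ as before.

**Hard distribution $\mathcal D^+$.** Take $U^4$ *copies*. Each copy has $m$ inner vertices, an independent graph from $\mathcal D$ on these vertices, and a gadget for each of them.

The copies are disjoint, except that corresponding units in different copies use the same remote pool. Call the union of the remote pools the *sink*. It has $mU^2\le U^3$ vertices.

Choose a uniform *special copy* $i^*$, and let $G^*$ be its inner graph. Add a *hub* adjacent to:

- every vertex of the sink;
- every anchor outside the special copy;
- the anchor of inner vertex $1$ in the special copy.

There are at most $U^{10}$ vertices, so their labels are distinct except with probability $U^{20}/n\le m^{-100}$. When they are distinct, make each unused label a vertex adjacent only to the hub. The distribution $\mathcal D^+$ is the distribution of this graph conditioned on distinct labels.

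No gadget joins its inner vertex to the sink. Therefore the whole graph is connected if and only if $G^*$ is connected.

Fix the random bits of the given protocol without increasing its error on $\mathcal D^+$. We work with the unconditioned construction, which we call the *true experiment*, and count a label collision as an error.

Let $\lambda$ be the complete layout. Let $\tau$ list the gadget transcripts of all copies. Let $\tau^*$ and $h^*$ be the transcripts and hidden states in the special copy, and let $M$ list the first messages of the sink.

The neighborhoods of the leaves, the anchors, the hub and the unused labels are determined by $(\lambda,i^*)$. Hence $(\lambda,i^*,\tau,M)$ determines the entire first round.

**Protocol for $\mathcal D$.** The $m$ players hold $G^*\sim\mathcal D$. Write $N(x)$ for the neighborhood of player $x$ in $G^*$. They proceed as follows, and give up if a required conditional distribution is undefined.

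1. Publicly sample $\lambda$, $i^*$, and the transcripts of the other copies, as in the true experiment. Sample $\tau^*$ from its distribution given $\lambda$ when the inner graph is *empty*. Sample $M$ from its true conditional distribution given $(\lambda,\tau)$. Everyone now knows a first round.

2. For each player $x$, publicly sample a list of $2^Bm^4$ independent candidates for $h_x$. Each is drawn from the distribution of $h_x$ given $\lambda$ and the messages of the children and private pools in $\tau_x$. This distribution does not depend on $N(x)$.

   Player $x$ selects the first candidate which, together with $N(x)$, produces the message assigned to $x$ in $\tau_x$. If there is none, the protocol gives up. Otherwise $x$ knows its entire neighborhood in the large graph. It broadcasts the index of its candidate together with its second-round message.

3. Everyone now knows $h^*$. Publicly sample the inner graphs and hidden states of the other copies from their true conditional distribution given $(\lambda,i^*,\tau,M,h^*)$.

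4. All neighborhoods other than those of the $m$ players are now public. Everyone computes the second-round messages of the other vertices. In each later round, the players send their own messages and all other messages are computed publicly. Return the output of the given protocol.

If $r=1$, stop after step 1 and return the output determined by the first round.

**Communication cost.** Step 1 uses no communication. Step 2 is one round, with messages of $B+\lceil4\log m\rceil+b$ bits. There are $r-2$ further rounds with $b$-bit messages. The case $r=1$ uses no communication.

**Error probability.** The true experiment can be sampled in the following order:

- (a) $\lambda$, $i^*$, $G^*$, and the transcripts of the other copies;
- (b) $\tau^*$;
- (c) $h^*$;
- (d) $M$;
- (e) the inner graphs and hidden states of the other copies.

Each item is drawn conditionally on all earlier ones. We compare this process with the protocol.

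Item (e) agrees with step 3. Indeed, the sink sees the special copy only through $\lambda$ and $h^*$, so the conditional distribution in (e) does not depend on $G^*$.

In (d), the protocol ignores $(G^*,h^*)$. Given $(\lambda,\tau)$, the pairs consisting of the inner graph and hidden state of each copy are independent. This is because they are independent given $\lambda$, and each copy's transcript is a function of its own pair and $\lambda$. The variable $M$ has at most $U^3B$ bits, and $i^*$ is independent of all these variables. By Fact 4, making this replacement in the true experiment changes it by at most
$$\sqrt{U^3B/U^4}\le U^{-1/3}.$$

In (c), the states $h_x$ are independent given $(\lambda,\tau^*,G^*)$, and the distribution of $h_x$ depends only on $(\lambda,\tau_x,N(x))$. Step 2 would sample exactly this distribution if the lists were infinite.

To bound the effect of finite lists, condition on $\lambda$, on $N(x)$, and on the messages of the children and private pools. In the true experiment, the message of $x$ is that of a random candidate. It has at most $2^B$ possible values. Except with probability $m^{-3}$, the value that occurs has probability at least $2^{-B}m^{-3}$. In that case the list contains no match with probability at most $e^{-m}$. Over all players, the finite lists cost at most $m(m^{-3}+e^{-m})$.

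Finally, in (b), the protocol replaces $G^*$ by the empty graph. Given $(\lambda,G^*)$, the transcripts $\tau_x$ are independent, and each depends on $G^*$ only through $N(x)$. Summing Lemma 5 over the $m$ players, this replacement costs $O(m^2U^{-1/11})=O(m^{-2})$.

Including label collisions, the error of the new protocol is at most $\varepsilon+O(m^{-2})\le\varepsilon+1/m$. This proves Lemma 7. ∎

## 5 A Matching Algorithm

**Theorem 2 (restated).** *For $\log^2 n\le b\le\log^3n$, a spanning forest can be found with high probability in $O(1+\log(\log^3n/b))$ rounds of $\mathsf{BCAST}(b)$.*

An edge is *known* once it has been broadcast. A *component* is a connected component of the known edges, and an edge is *live* if it joins two different components.

We maintain an orientation of the live edges that is known to both endpoints of each edge. The *load* of a vertex is the number of components entered by its outgoing edges. Initially we orient edges by their labels, so every load is at most $n$. A vertex whose message would exceed the stated length truncates it, and we count this as a failure.

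**Lemma 8.** *If all loads are at most $D$, then three rounds with $O(\log^2n)$-bit messages make all loads $O(\sqrt D\log^2n)$, with high probability.*

**Lemma 9.** *If all loads are at most $D$, where $2\le D\le n$, then two rounds with $O(\log^2n\log D)$-bit messages find a spanning forest, with high probability.*

*Proof of Theorem 2.* After $j$ applications of Lemma 8, the load bound satisfies $\log D\le2^{-j}\log n+O(\log\log n)$. Take $j=\lceil\log(\log^3n/b)\rceil$. These applications use $O(j)$ rounds, because $b\ge\log^2n$.

The messages in Lemma 9 then have $O(b+\log^2n\log\log n)$ bits. If $b\ge\log^2n\log\log n$, they take $O(1)$ rounds. Otherwise they take $O(\log\log n)=O(j)$ rounds. ∎

### 5.1 Reducing the load

The idea of directing merges toward prominent components appears in [JN17]. Here prominence is measured by random marks, and it is computed from sampled stars.

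*Proof of Lemma 8.* Let $\mathcal C$ be the set of components at the start. Form a bipartite graph between the vertices and $\mathcal C$, joining $x$ to $A$ when $x$ has an outgoing edge into $A$. In that case we call $x$ a *tail* of $A$. The *star* of $A$ consists of its edges in this bipartite graph.

Let $L=\lceil\gamma\log n\rceil$ for a large constant $\gamma$. Publicly sample the following.

- Nested sets of *marks* $\mathcal C=\mathcal M_0\supseteq\mathcal M_1\supseteq\dots\supseteq\mathcal M_L$, where each step keeps each member with probability $1/2$. With high probability, $\mathcal M_L=\emptyset$.
- Independent sets $\mathcal S_1,\dots,\mathcal S_L\subseteq\mathcal C$, each containing each component with probability $1/D$.

**First round.** Each vertex broadcasts one edge into each sampled component of which it is a tail. With high probability this is $O(\log n)$ edges.

Let $H_i$ be the union of the stars of $\mathcal S_1\cup\dots\cup\mathcal S_i$. These graphs are now public. Say that $A$ is *of level $i$* if it is connected to a member of $\mathcal M_i$, possibly itself, in the union of $H_i$ and the star of $A$. In that case, let $\beta_i(A)$ be the first such member in a fixed order.

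Every component is of level $0$. The *rank* of $A$ is the largest $i$ for which it is of level $i$. All ranks are less than $L$.

Put $\Lambda=\lceil\gamma D\log n\rceil$. With high probability, the following holds for every $A\in\mathcal C$ and every $i<L$:

> $(\star)$ If the level-$i$ components sharing a tail with $A$ have at least $\Lambda$ distinct values of $\beta_i$, then $A$ is of level $i+1$.

To prove it, condition on the marks and samples with indices at most $i$. Choose $\Lambda$ such components $A'$ with distinct values $\beta_i(A')$. For each one, independently with probability $1/(2D)$, we have both $A'\in\mathcal S_{i+1}$ and $\beta_i(A')\in\mathcal M_{i+1}$.

When this happens, the star of $A'$ lies in $H_{i+1}$. The common tail is then connected to $\beta_i(A')$ in $H_{i+1}$, so $A$ is of level $i+1$. The probability that it never happens is at most $e^{-\Lambda/(2D)}$. A union bound proves $(\star)$.

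**Second round.** Each vertex examines the tails of its incoming edges. It finds the largest $i$ for which one of them is connected to a member of $\mathcal M_i$ in $H_i$, and the first such member. It broadcasts $i$ and an incoming edge that attains this choice, if there is one.

Everyone can now compute all ranks. Moreover, each component $A$ of rank $i$ is connected to $\beta_i(A)$ by known edges.

Call the components after this round *clusters*. A component $A$ of rank $i$ is not of level $i+1$. By $(\star)$, the rank-$i$ members of $\mathcal C$ that share a tail with $A$ therefore lie in fewer than $\Lambda$ clusters.

**Third round.** Let $d=\lceil\sqrt D\rceil$. Publicly declare each cluster a *center* with probability $\min\{1,\gamma\log n/d\}$.

A vertex $x$ is *$i$-heavy* if the rank-$i$ members of $\mathcal C$ of which it is a tail lie in at least $d$ clusters. With high probability, one of those clusters is then a center.

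For each $i$ such that $x$ is $i$-heavy, $x$ broadcasts $i$ and an outgoing edge into a rank-$i$ member of $\mathcal C$ that lies in a center. This is at most $L$ edges.

**The new orientation.** Reverse an edge from $x$ into a rank-$i$ member of $\mathcal C$ exactly when $x$ is $i$-heavy. Both endpoints can apply this rule.

The unreversed edges of a vertex enter fewer than $dL$ clusters. Now consider the edges that were reversed to leave a vertex $y\in A$, where $A$ has rank $i$. Each ends at an $i$-heavy tail of $A$. That tail is now connected to a center among the fewer than $\Lambda$ clusters identified for $A$ in the second round.

With high probability, the number of centers among those clusters is $O(\Lambda\log n/d+\log n)$. Thus every load is $O(\sqrt D\log^2n)$. ∎

### 5.2 Finishing at small load

This step is the AGM sketch [AGM12] with fewer sampling rates.

*Proof of Lemma 9.* A *pair* $(x,A)$ consists of a current component $A$ and a tail $x$ of $A$. Each vertex is the tail of at most $D$ pairs.

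Give each vertex an integer vector indexed by all potential pairs. Every live edge from $x$ to $y\in A$ contributes $+1$ to coordinate $(x,A)$ of the vector of $x$, and $-1$ to the same coordinate of the vector of $y$. If we sum these vectors over a union $W$ of components, the support is exactly the set of pairs crossing between $W$ and its complement.

We use the standard one-sparse recovery sketch. For a vector $z$, it consists of
$$\sum_e z_e,\qquad \sum_e e\,z_e,\qquad \sum_e z_e\,\theta^e$$
modulo a sufficiently large prime of size $\mathrm{poly}(n)$, where $\theta$ is random. It is linear and has $O(\log n)$ bits. With high probability it returns the nonzero coordinate if there is exactly one, and rejects otherwise.

For each of $O(\log n)$ independent iterations, every vertex sends:

- its outgoing pairs that lie in a public sample of rate $1/D$;
- for each $i=0,\dots,\lceil\log D\rceil$, the one-sparse recovery sketch of its vector restricted to a public sample of rate $2^{-i}$.

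Over all iterations, the first item has $O(\log n)$ pairs with high probability. The total length is $O(\log^2n\log D)$ bits.

Everyone then merges components locally, using fresh randomness in each iteration. Suppose a current union $W$ has $k\ge1$ crossing pairs. If $k\ge D$, one is reported directly with probability at least $1-1/e$. If $k<D$, the sample of rate $2^{-\lceil\log k\rceil}$ contains exactly one with constant probability, and the summed sketches recover it.

Each iteration therefore reduces the expected number of unfinished unions by a constant factor. After $O(\log n)$ iterations, with high probability, we have a spanning forest on the components whose edges are pairs.

One more round converts these pairs into graph edges. Root the forest, and let $(x,A)$ be the pair joining a component to its parent. If $x$ lies in the child component, it broadcasts an edge into $A$. If $A$ is the child component, each vertex of $A$ adjacent to $x$ broadcasts its edge to $x$. Each vertex sends at most one edge, and the known edges now contain a spanning forest of $G$. ∎

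## References

[AGM12] K. J. Ahn, S. Guha and A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.

[AKZ22] S. Assadi, G. Kol and Z. Zhang. Rounds vs communication tradeoffs for maximal independent sets. FOCS 2022.

[ANRW15] N. Alon, N. Nisan, R. Raz and O. Weinstein. Welfare maximization with limited interaction. FOCS 2015.

[HKT+19] J. Holm, V. King, M. Thorup, O. Zamir and U. Zwick. Random $k$-out subgraph leaves only $O(n/k)$ inter-component edges. FOCS 2019.

[HL26] J. Holm and D. R. Lolck. Deterministic distributed graph connectivity sketching: beating the naive sketch. arXiv:2611.32155.

[JN17] T. Jurdziński and K. Nowicki. MSF and connectivity in limited variants of the congested clique. arXiv:1703.02743.

[JN18] T. Jurdziński and K. Nowicki. MST in $O(1)$ rounds of congested clique. SODA 2018.

[MT16] P. Montealegre and I. Todinca. Deterministic graph connectivity in the broadcast congested clique. arXiv:1602.04095.

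[NY19] J. Nelson and H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019.

[PP19] S. Pai and S. V. Pemmaraju. Connectivity lower bounds in broadcast congested clique. arXiv:1905.09016.

[RT26] P. Robinson and M. M. Tan. Polynomial lower bounds for distributed graph sketching with tiny error: connectivity and spanning tree construction. arXiv:2609.05795.

[Yu21] H. Yu. Tight distributed sketching lower bound for connectivity. SODA 2021; arXiv:2007.12323.
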